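\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\textbf{Remark}}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Explicit Restricted Isometries in $\ell_p$ with Nearly Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Restricted isometries are a basic tool of sparse recovery, and the best ones
are usually random. For the $\ell_p$ norm with $1<p<2$, a matrix that
preserves all $k$-sparse vectors of length $N\geq k^2$ needs order $k^p$ rows,
and random matrices attain this bound up to logarithmic factors. The known
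explicit constructions have a larger exponent, which equals $2$ for most values
of $p$. We close this gap in the exponent. For every $1<p<2$ and $\gamma>0$, we
construct deterministically a restricted isometry with
$(k+\mathrm{polylog}\,N)^{p+\gamma}$ rows and
$(k+\mathrm{polylog}\,N)^{p-1+\gamma}$ nonzero entries per column. Neither
exponent can be lowered by more than $\gamma$, and each nonzero entry can be
located in polylogarithmic time. The main step is a leftover hash inequality of
order $p$ for an explicit family with nearly the smallest possible number of
functions. It is obtained by using each piece of the seed twice, in a staggered
order. As an application, an $\ell_1$-penalized estimator recovers sparse
vectors from these measurements under any noise that is bounded in $\ell_p$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The restricted isometry property was introduced by Cand\`es and Tao \cite{CT},
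and much of the theory of sparse recovery rests on it. Random matrices have the
property with very few rows, but finding such matrices deterministically has
proved difficult. In the Euclidean norm, about $k\log(N/k)$ random rows suffice
for $k$-sparse vectors of length $N$, while the classical explicit
constructions use at least $k^2$ rows. The exponent $2$ was first lowered by
Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK}. K\"ummerle and
Mixon \cite{KM} recently reached sparsity $m^{2/3-o(1)}$ with $m$ rows.

The same question arises in other norms. An $m\times N$ matrix $A$ is called
$(k,\delta)$-RIP$_p$ if
\begin{equation}\label{eq:rip}
(1-\delta)\norm{x}_p^p\leq\norm{Ax}_p^p\leq(1+\delta)\norm{x}_p^p
\quad\text{for all $x\in\R^N$ with at most $k$ nonzero entries.}
\end{equation}
Berinde, Gilbert, Indyk, Karloff and Strauss \cite{BGIKS} show that lossless
expanders give such matrices for $p=1$ and for $p$ within $O(1/\log N)$ of $1$.
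Allen-Zhu, Gelashvili and Razenshteyn \cite{AGR} determine the optimal size for
general $p$. When $p\neq2$ and $N$ is large compared with $k$, the optimal
number of rows is $k^p$ and the optimal number of nonzero entries per column is
$k^{p-1}$, up to logarithmic factors. They also explain that (\ref{eq:rip}) is
the property that governs recovery when the measurement noise is bounded in
$\ell_p$.

Two ranges of $p$ already have nearly optimal explicit matrices. For $p=1$ they
come from the expanders of Guruswami, Umans and Vadhan \cite{GUV}. For $p>2$
they come from set systems with small pairwise intersections, which are the
objects used in \cite{AGR}. For $1<p<2$, however, the matrices of \cite{AGR}
are random, and neither tool gives the right exponent. Small pairwise
intersections lead to $k^2$ rows. The expander argument asks for a relative
loss of about $k^{1-p}$ on sets of size $k$. With the graphs of \cite{GUV},
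this costs $k^{(s+1)(p-1+1/s)}$ rows for some integer $s$. That exponent is at
least $(1+\sqrt{p-1})^2$, which exceeds $2$ once $p\geq1.18$. Guruswami,
Manohar and Mosheiff \cite{GMM} study a different regime, in which $k$ and $m$
are proportional to $N$. To our knowledge, no explicit construction has
approached the exponent $p$ for any fixed $p\in(1,2)$.

We give such a construction for the whole range $1<p<2$. Our matrices come from
families of hash functions. Write $h_*w$ for the vector of bucket sums of a
vector $w$ under a map $h$. Hayashi \cite{Hay} shows that a function drawn from
a universal family with $b$ buckets satisfies
\begin{equation}\label{eq:hayashi}
\E\norm{h_*w}_p^p\leq\norm{w}_p^p+b^{1-p}\norm{w}_1^p\qquad(w\geq0,\ 1<p\leq2).
\end{equation}
The first term accounts for a few heavy coordinates, which no hashing can
spread, and the second for the remaining mass. A universal family has at least
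$b$ members, and this is the source of the $k^2$ bound. We show that
essentially the same inequality holds for an explicit family with only about
$b^{p-1}$ members.

The construction has two ingredients. The graphs of \cite{GUV} shrink the
domain, and an optimal family on the small domain is found by exhaustive
search. Combining a reduction with a small optimal object is a familiar method;
see Naor, Schulman and Srinivasan \cite{NSS} and Capalbo, Reingold, Vadhan and
Wigderson \cite{CRVW}. So is concatenating several outputs computed from one
source; see Wigderson and Zuckerman \cite{WZ}. The difficulty here is that each
ingredient needs the entire seed. For a suitable sparse vector, a single choice
of seed in either of them merges all the coordinates, so composing them would
square the size of the family. We avoid this by letting the two ingredients
share their seeds with a delay of one step.

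Section \ref{sec:method} sets up the notation and describes the construction.
Section \ref{sec:theory} states its properties and the matching lower bounds.
Section \ref{sec:recovery} treats sparse recovery, and Section
\ref{sec:discussion} lists what remains open. The appendix contains the proofs.

\section{Model and Method}\label{sec:method}

Throughout, $p\in(1,2)$ is fixed and $N\geq2$. We write
\[
r=p-1,\qquad L=\log_2(2N),\qquad [N]=\{1,\dots,N\}.
\]
The letter $C$ denotes constants that depend only on $p$ and on the accuracy
parameter at hand. Its value may change from one occurrence to the next.

A \emph{family} is a list $(h_y)$ of maps from $[N]$ to a common set of $M$
\emph{buckets}, indexed by $D$ \emph{seeds} $y$. Expectations are over a
uniformly chosen seed. For $w\in\R^N$ and a bucket $z$, put
$(h_*w)_z=\sum_{i:h(i)=z}w_i$. We call a family
\emph{$(a,\theta)$-dispersive} if
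\begin{equation}\label{eq:disp}
\E\norm{(h_y)_*w}_p^p\leq a\norm{w}_p^p+\theta\norm{w}_1^p
\qquad\text{for all } w\in\R^N \text{ with } w\geq0 .
\end{equation}
We use three operations on families.

\begin{description}
\item[Concatenation.] The concatenation of $(h_y)$ and $(h'_{y'})$ has seeds
$(y,y')$ and maps $i$ to $(h_y(i),h'_{y'}(i))$.

\item[Staggering.] Let $(F_y)$ be a family on $[N]$ with bucket set $\mathcal U$,
and let $J\geq2$. Let $(G_y)$ be a family on $\mathcal U^{J-1}$ with the same
seed set. Shorter tuples are padded with a fixed symbol. For a seed
$(y_1,\dots,y_J)$, define
\begin{equation}\label{eq:stagger}
Z_j(i)=G_{y_j}\bigl(F_{y_1}(i),\dots,F_{y_{j-1}}(i)\bigr),\qquad 2\leq j\leq J .
\end{equation}
The \emph{staggered family} maps $i$ to $(Z_2(i),\dots,Z_J(i))$. Thus $y_j$ is
used first by $G$, on data that do not depend on it. Afterwards it is used by
$F$, to prepare data for the later steps. The values of $F$ are not part of the
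output.

\item[Passing to a matrix.] The matrix of a family has $DM$ rows, indexed by
the pairs $(y,z)$, and entries
\begin{equation}\label{eq:matrix}
A_{(y,z),i}=D^{-1/p}\,1\{h_y(i)=z\}.
\end{equation}
Each column has $D$ nonzero entries, and
$\norm{Ax}_p^p=\E\norm{(h_y)_*x}_p^p$.
\end{description}

The algebraic ingredient is the following result, which we state in the
language of families.

\begin{thm}[{Guruswami, Umans and Vadhan \cite[Theorem 3.3]{GUV}}]\label{thm:guv}
Let $q$ be a power of $2$, let $n,g,s$ be positive integers, and let $E$ be an
irreducible polynomial of degree $n$ over $\F_q$. For a polynomial $f$ of
degree less than $n$ and $y\in\F_q$, put
\[
F_y(f)=\bigl((f^{g^j}\bmod E)(y)\bigr)_{0\leq j<s}\in\F_q^s .
\]
Then every set $T$ of at most $g^s$ such polynomials satisfies
\[
\sum_{y\in\F_q}|F_y(T)|\geq\{q-(n-1)(g-1)s\}\,|T| .
\]
\end{thm}

The field $\F_q$ and the polynomial $E$ can be found deterministically in time
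polynomial in $n$ and $\log q$; see Shoup \cite{Sho}. We always take
$n=\lceil L\rceil$ and identify $[N]$ with a set of polynomials of degree less
than $n$.

\section{Theoretical Properties}\label{sec:theory}

We first record how the parameters in (\ref{eq:disp}) behave under
concatenation, and how they can be read off from the expansion of sets.

\begin{lem}[On Concatenation]\label{lem:concat}
The concatenation of an $(a,\theta)$-dispersive family with an
$(a',\theta')$-dispersive family is $(a'+\theta'a,\theta\theta')$-dispersive.
In particular, if $\theta\leq1/2$, the concatenation of $t$ copies of an
$(a,\theta)$-dispersive family is $(2a,\theta^t)$-dispersive.
\end{lem}

\begin{lem}[From Expansion to Dispersion]\label{lem:expand}
Suppose that a family on $[N]$ satisfies
\begin{equation}\label{eq:expand}
\E|h_y(T)|\geq(1-\eta|T|^r)\,|T|\qquad\text{for all } T\subset[N].
\end{equation}
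Then it is $(15L,144\eta L^2)$-dispersive.
\end{lem}

The next lemma is the key step. Its point is that $J$ seeds yield $J-1$ factors
of $\theta$, although both ingredients are used $J-1$ times.

\begin{lem}[On Staggering]\label{lem:stagger}
Suppose that $(F_y)$ is $(a_F,\theta)$-dispersive and $(G_y)$ is
$(a_G,\theta)$-dispersive, where $\theta\leq1/2$ and $a_G\geq1$. Then the
staggered family is $(4a_Fa_G,\,Ja_G\theta^{J-1})$-dispersive.
\end{lem}

\subsection{Hash Families and Restricted Isometries}

Staggering reduces the construction of a family on $[N]$ to the same problem on
a domain of polylogarithmic size, with an arbitrarily small loss in the
exponents. Three such reductions make exhaustive search affordable.

\begin{thm}[Explicit Dispersive Families]\label{thm:hash}
For every $\varepsilon\in(0,1)$ there is a constant $C$ with the following
property. For all $N\geq2$ and all integers $b\geq L^C$, there is a
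$(b^{\varepsilon},b^{-r})$-dispersive family on $[N]$ with
\begin{equation}\label{eq:size}
D\leq b^{r+\varepsilon}\qquad\text{and}\qquad M\leq b^{1+\varepsilon}.
\end{equation}
A deterministic algorithm computes $h_y(i)$ from $(N,b,y,i)$ in time
$\{\log(Nb)\}^C$.
\end{thm}

Our main result follows.

\begin{thm}[Explicit Restricted Isometries]\label{thm:main}
For every $p\in(1,2)$ and $\gamma\in(0,1)$ there is a constant $C$ with the
following property. Let $1\leq k\leq N$ and $0<\delta\leq1/2$, and put
$K=k+L^C$. There is a $(k,\delta)$-RIP$_p$ matrix with $N$ columns, $m$ rows
and exactly $d$ nonzero entries in each column, where
\[
m\leq\delta^{-C}K^{p+\gamma}\qquad\text{and}\qquad
d\leq\delta^{-C}K^{p-1+\gamma}.
\]
All nonzero entries equal $d^{-1/p}$. A deterministic algorithm finds the
position of any given nonzero entry of any given column in time
$\{\log(N/\delta)\}^C$.
\end{thm}

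\begin{rem}
The theorem places no upper bound on $N$ in terms of $k$. For fixed $\delta$,
it gives $m=O(k^{p+\gamma})$ whenever $N\leq\exp(k^{c})$, where $c>0$ depends
only on $p$ and $\gamma$.
\end{rem}

\subsection{Optimality of the Exponents}

The following lower bounds are due to \cite{AGR}. We include a short proof, so
that the comparison with Theorem \ref{thm:main} can be checked directly.

\begin{prop}[Lower Bounds]\label{prop:lower}
Let $A$ be an $m\times N$ matrix that is $(k,1/2)$-RIP$_p$ and has at most $d$
nonzero entries per column. If $N\geq k^2$, then $m\geq c_pk^p$, where $c_p>0$
depends only on $p$. If $N\geq km$, then $d\geq k^{p-1}/3$.
\end{prop}

\begin{rem}
The exponents in Theorem \ref{thm:hash} are also optimal up to $\varepsilon$.
Take an $(a,\theta)$-dispersive family, put
$t=\lceil(a/\theta)^{1/r}\rceil$, and suppose that $N\geq tM$. For any one
seed, some $t$ points share a bucket. If $w$ is their indicator, the right side
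of (\ref{eq:disp}) is at most $2\theta t^p$. The left side is at least $t^p/D$,
and by H\"older's inequality it is at least $t^p/M^r$. Hence
$D\geq1/(2\theta)$ and $M\geq(2\theta)^{-1/r}$.
\end{rem}

\section{Sparse Recovery under $\ell_p$-Bounded Noise}\label{sec:recovery}

Suppose that we observe $Y=Ax+e$, where $x$ is approximately sparse and the
noise $e$ is arbitrary. Let $p'=p/(p-1)$, and let $\sigma_k(x)$ be the $\ell_1$
distance from $x$ to the set of $k$-sparse vectors. Consider the penalized
estimator
\begin{equation}\label{eq:est}
\hat x\in\arg\min_{z\in\R^N}\ \bigl\{\norm{z}_1+4k^{1/p'}\norm{Y-Az}_p\bigr\}.
\end{equation}
This is a convex program, and its penalty level does not depend on the size of
the noise. The passage from (\ref{eq:rip}) to a recovery guarantee is the
argument of Cand\`es, Romberg and Tao \cite{CRT}, which was adapted to $\ell_p$
in \cite{AGR}. What is new below is that the matrix is explicit.

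\begin{thm}[Stable Recovery]\label{thm:recovery}
Let $k'=\min\{N,(1+\lceil9^{p'}\rceil)k\}$, and let $A$ be the
$(k',1/2)$-RIP$_p$ matrix of Theorem \ref{thm:main}, which has
$O\{(k+L^C)^{p+\gamma}\}$ rows. Then, for all $x$ and $e$,
\[
\norm{\hat x-x}_p\leq2k^{-1/p'}\sigma_k(x)+8\norm{e}_p .
\]
\end{thm}

\section{Conclusion and Discussion}\label{sec:discussion}

For every $1<p<2$ we have constructed explicit restricted isometries in
$\ell_p$ whose number of rows and column sparsity have the optimal exponents,
up to an arbitrarily small loss. Together with the known constructions for
$p=1$ and $p>2$, this leaves $p=2$ as the only finite $p\geq1$ for which
explicit matrices are not known to approach the optimal exponent when $N$ is a
large power of $k$.

The result has three limitations. First, the loss is a factor $k^\gamma$,
whereas random matrices lose only logarithmic factors. Second, the bound $k^p$
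is known to be optimal only for $N\geq k^2$, and we make no claim of optimality
for larger $k$. Third, the method says nothing new about $p=2$. Our matrices
work because the columns in a sparse set rarely overlap. In the Euclidean norm
this forces order $k^2$ rows, and any improvement has to exploit cancellation.

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:concat}]
Fix $y$, and apply (\ref{eq:disp}) for the second family to the restriction of
$w$ to each bucket of $h_y$. Summing over these buckets gives
\[
\E_{y'}\norm{(h_y,h'_{y'})_*w}_p^p\leq a'\norm{w}_p^p+\theta'\norm{(h_y)_*w}_p^p .
\]
Averaging over $y$ proves the first claim. By induction, $t$ copies are
$(a(1+\theta+\dots+\theta^{t-1}),\theta^t)$-dispersive, which proves the
second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:expand}]
We first consider indicators, and then general vectors.

\textbf{On indicators.} Let $S\subset[N]$ have size $s\geq1$. For $i\in S$, let
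$\ell_y(i)$ be the number of points of $S$ in the bucket of $i$. For
$2\leq\lambda\leq s$, let $f(\lambda)$ be the probability that
$\ell_y(i)\geq\lambda$ when $i\in S$ and $y$ are uniform.

Put $t=\lceil2s/\lambda\rceil$, so that $t\leq s$ and $t\leq3s/\lambda$. Let
$T$ be a uniformly random subset of $S$ of size $t$. If a bucket $B$ contains
$\ell\geq\lambda$ points of $S$, then $\E_T|T\cap B|=t\ell/s\geq2$. Therefore
\[
\E_T(|T\cap B|-1)_+\geq t\ell/(2s).
\]
Now $|T|-|h_y(T)|=\sum_B(|T\cap B|-1)_+$. We keep only the buckets with
$\ell\geq\lambda$, average over $T$ and $y$, and use (\ref{eq:expand}). This
gives $tf(\lambda)/2\leq\eta t^{1+r}$, and so
$f(\lambda)\leq6\eta(s/\lambda)^r$. Splitting the values of $\ell_y(i)$
dyadically, we obtain
\begin{equation}\label{eq:flat}
\E\norm{(h_y)_*1_S}_p^p=s\,\E\,\ell_y(i)^r
\leq s\Bigl\{1+\sum_{j=1}^{\lfloor\log_2s\rfloor}2^{(j+1)r}f(2^j)\Bigr\}
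\leq s+12\eta Ls^p .
\end{equation}

\textbf{On general vectors.} By homogeneity, assume that $\max_iw_i=1$. For
$0\leq j<\lceil L\rceil$, let $S_j=\{i:2^{-j-1}<w_i\leq2^{-j}\}$. Let $w'$ be
the part of $w$ outside these sets. Its entries are at most $1/(2N)$, so
$\norm{(h_y)_*w'}_p\leq\norm{w'}_1\leq\norm{w}_p$. Coordinatewise,
$w\leq w'+\sum_j2^{-j}1_{S_j}$, and this sum has at most $3L$ terms. By the
triangle inequality and H\"older's inequality,
\[
\norm{(h_y)_*w}_p^p\leq3L\Bigl\{\norm{w}_p^p+\sum_j2^{-jp}\norm{(h_y)_*1_{S_j}}_p^p\Bigr\}.
\]
Moreover, $\sum_j2^{-jp}|S_j|\leq4\norm{w}_p^p$ and
$\sum_j(2^{-j}|S_j|)^p\leq4\norm{w}_1^p$. Taking expectations and using
(\ref{eq:flat}) gives the bound
$3L(5\norm{w}_p^p+48\eta L\norm{w}_1^p)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stagger}]
Fix $w\geq0$. Write $F_{\leq j}=(F_{y_1},\dots,F_{y_j})$ and
$Z_{\leq j}=(Z_2,\dots,Z_j)$, where $Z_{\leq1}$ is a constant map. Put
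\[
\Psi_j=\E\norm{(F_{\leq j})_*w}_p^p,\qquad
\Phi_j=\E\norm{(Z_{\leq j})_*w}_p^p .
\]
Then $\Phi_1=\norm{w}_1^p$. By Lemma \ref{lem:concat},
\begin{equation}\label{eq:psi}
\Psi_j\leq2a_F\norm{w}_p^p+\theta^j\norm{w}_1^p .
\end{equation}

Let $j\geq2$ and condition on $y_1,\dots,y_{j-1}$. The vector
$v=(F_{\leq j-1})_*w$ is then a fixed nonnegative vector on the domain of $G$.
By (\ref{eq:stagger}), $Z_{\leq j-1}(i)$ is a fixed function of
$F_{\leq j-1}(i)$. Its values therefore partition the support of $v$ into
classes, and the masses of these classes are the entries of
$(Z_{\leq j-1})_*w$.

The buckets of $Z_{\leq j}$ are obtained by splitting each class with
$G_{y_j}$, and $y_j$ is still uniform. We apply (\ref{eq:disp}) for $G$ to the
restriction of $v$ to each class and sum over the classes. This gives
\[
\E_{y_j}\norm{(Z_{\leq j})_*w}_p^p\leq a_G\norm{v}_p^p+\theta\norm{(Z_{\leq j-1})_*w}_p^p .
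\]
Hence $\Phi_j\leq a_G\Psi_{j-1}+\theta\Phi_{j-1}$. Iterating and using
(\ref{eq:psi}), we find
\begin{align*}
\Phi_J&\leq\theta^{J-1}\norm{w}_1^p
+a_G\sum_{j=2}^J\theta^{J-j}\bigl(2a_F\norm{w}_p^p+\theta^{j-1}\norm{w}_1^p\bigr)\\
&\leq4a_Fa_G\norm{w}_p^p+Ja_G\theta^{J-1}\norm{w}_1^p . \qedhere
\end{align*}
\end{proof}

Two more lemmas are needed for Theorem \ref{thm:hash}. They refer to the
following statement, which is that theorem without its bound on the running
time.

\begin{description}
\item[Statement (A):] For every rational $\varepsilon\in(0,1)$ there is a
constant $C$ such that, for all $N\geq2$ and all integers $b\geq L^C$, an
algorithm evaluates a $(b^\varepsilon,b^{-r})$-dispersive family on $[N]$ that
satisfies (\ref{eq:size}).
\end{description}

Note that $L\geq2$. Hence any lower bound of the form $L^C$ can be made to
exceed a given constant by enlarging $C$.

\begin{lem}[Exhaustive Search]\label{lem:search}
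Statement (A) holds with evaluation time $\exp\{(Nb)^C\}$.
\end{lem}

\begin{proof}
Fix a rational $\rho\in[r,1]$ with $\rho\leq r+\varepsilon/8$. Put
$M=\lceil b^{1+\varepsilon/2}\rceil$ and $D=\lceil M^\rho\lceil L\rceil\rceil$.
We claim that some family with these parameters satisfies
\begin{equation}\label{eq:random}
\E|h_y(T)|\geq\{1-6(|T|/M)^\rho\}\,|T|\qquad\text{for all }T\subset[N].
\end{equation}

Choose all values $h_y(i)$ independently and uniformly. Let $|T|=t\geq1$ and
$\tau=6(t/M)^\rho$. We may assume that $\tau<1$, and then $t/M\leq\tau/6$.
Expose the $tD$ values on $T$ one at a time. Each of them repeats an earlier
value for the same seed with conditional probability at most $\tau/6$. The
number of repetitions is $\sum_y(t-|h_y(T)|)$. With
$u=\lceil\tau tD\rceil$, the probability of at least $u$ repetitions is at most
\[
\binom{tD}{u}(\tau/6)^u\leq(e/6)^u\leq2^{-\tau tD}\leq(2N)^{-6t},
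\]
because $\tau D\geq6L$. The sum of these probabilities over all nonempty $T$ is
less than $1$, which proves the claim.

We take the lexicographically first family that satisfies (\ref{eq:random}).
It can be found in time $\exp\{(Nb)^C\}$. It satisfies (\ref{eq:expand}) with
$\eta=6M^{-r}$: for $|T|\leq M$ this holds because $\rho\geq r$, and for
$|T|>M$ it is trivial. By Lemma \ref{lem:expand}, the family is
$(15L,864L^2M^{-r})$-dispersive. If $b\geq L^C$ with $C$ large, then
$15L\leq b^\varepsilon$ and $864L^2M^{-r}\leq b^{-r}$, and (\ref{eq:size})
holds.
\end{proof}

\begin{lem}[Reduction of the Domain]\label{lem:reduce}
Suppose that Statement (A) holds for some algorithm. Then it holds for a second
algorithm with the following cost. One evaluation takes time
$\{\log(Nb)\}^C$, plus at most $\{\log(Nb)\}^C$ calls to the first algorithm.
These calls use a fixed accuracy, and their two size parameters are at most
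$L^C$.
\end{lem}

\begin{proof}
Fix a rational $\kappa\in(0,r\varepsilon/12]$ and put $J=\lceil2/\kappa\rceil$.
Fix positive integers $u,v,s$ such that
\[
v\geq1/\kappa,\qquad r+\kappa\leq u/v\leq r+2\kappa,\qquad s\geq u/r .
\]
Let $g$ be the least power of $2$ with $g\geq\lceil L\rceil^{C_1}$, where $C_1$
is a large integer depending on these constants. Put
\[
q=g^u,\qquad b_0=g^v,\qquad \theta=b_0^{\kappa-r},\qquad b_1=b_0^J .
\]
Then $g\leq b_0^\kappa$ and $b_0^{r+\kappa}\leq q\leq b_0^{r+2\kappa}$. For
large $C_1$ we also have $\theta\leq1/2$.

\textbf{On the family $F$.} Take $(F_y)_{y\in\F_q}$ from Theorem \ref{thm:guv}.
It satisfies (\ref{eq:expand}) with $\eta=ngs/q$. For $|T|\leq g^s$ this
follows from the theorem. For $|T|>g^s$ it is trivial, since then
$|T|^r\geq q$. By Lemma \ref{lem:expand}, and for large $C_1$, the family is
$(g,g^2/q)$-dispersive. Since $g^2/q\leq b_0^{\kappa-r}$, it is
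$(g,\theta)$-dispersive.

\textbf{On the family $G$.} Let $U=q^{s(J-1)}$. Apply the first algorithm on a
domain of size $U$, with parameter $b_0$ and accuracy $\kappa$. This is allowed
for large $C_1$, because $b_0$ is a power of $g$ while $\log U=O(\log g)$. Both
$U$ and $b_0$ are at most $L^C$.

We obtain a $(b_0^\kappa,b_0^{-r})$-dispersive family with at most
$b_0^{1+\kappa}$ buckets and with $D_0\leq b_0^{r+\kappa}\leq q$ seeds.
Re-index it by $\F_q$, using each of its maps at most
$\lceil q/D_0\rceil\leq2q/D_0$ times. This at most doubles any nonnegative
average. Since $2b_0^{-r}\leq\theta$, the resulting family
$(G_y)_{y\in\F_q}$ is $(2b_0^\kappa,\theta)$-dispersive.

\textbf{On the staggered family.} It has $q^J\leq b_1^{r+2\kappa}$ seeds and at
most $b_1^{1+\kappa}$ buckets. By Lemma \ref{lem:stagger}, it is
$(8gb_0^\kappa,\,2Jb_0^\kappa\theta^{J-1})$-dispersive. For large $C_1$ we have
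$8gb_0^\kappa\leq b_1$ and $2J\leq b_0^\kappa$. Since $\kappa J\geq\kappa+r$,
\[
2Jb_0^\kappa\theta^{J-1}\leq b_0^{(\kappa-r)J+\kappa+r}\leq b_1^{-(r-2\kappa)} .
\]
The staggered family is therefore $(b_1,b_1^{-(r-2\kappa)})$-dispersive, and
its second parameter is at most $1/2$ for large $C_1$.

\textbf{On the final family.} Let $t$ be the least integer with
$b_1^t\geq b^{1+\varepsilon/4}$, and concatenate $t$ copies of the staggered
family. If $b\geq L^C$ with $C$ large, then $b_1\leq b^{\varepsilon/12}$ and
$2b_1\leq b^\varepsilon$. In particular, $b_1^t\leq b^{1+\varepsilon/3}$. Note
that
\[
(1+\varepsilon/4)(r-2\kappa)\geq r(1+\varepsilon/4)(1-\varepsilon/6)\geq r .
\]
By Lemma \ref{lem:concat}, the concatenation is
$(b^\varepsilon,b^{-r})$-dispersive. Its numbers of seeds and buckets satisfy
\[
D\leq b^{(1+\varepsilon/3)(r+2\kappa)}\leq b^{r+\varepsilon},\qquad
M\leq b^{(1+\varepsilon/3)(1+\kappa)}\leq b^{1+\varepsilon}.
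\]
One evaluation uses at most $tJ=O(\log b)$ evaluations of each of $F$ and $G$,
and an evaluation of $F$ takes time $L^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hash}]
It suffices to treat rational $\varepsilon$. Start from Lemma \ref{lem:search}
and apply Lemma \ref{lem:reduce} three times. Up to a factor
$\{\log(Nb)\}^C$, the successive evaluation times for large $N$ are
\[
\exp(L^C),\qquad\exp\{(\log L)^C\},\qquad\exp\{(\log\log L)^C\}.
\]
The last of these is $O(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $\nu\geq1/r$ and a rational
$\varepsilon\in(0,\gamma/(2\nu+4)]$. Put $\eta=\delta/(6\nu)$. Take the family
of Theorem \ref{thm:hash} with $b=\max\{k,\lceil L\rceil^{C_2}\}$, where $C_2$
is a large integer.

\textbf{On the leading constant.} Let $q'$ be the least power of $2$ with
$q'\geq n(b^\varepsilon/\eta)^\nu$. Consider the family $f\mapsto f(y)$,
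$y\in\F_{q'}$, on the polynomials of degree less than $n$ over $\F_{q'}$. Two
distinct points collide with probability at most
$\pi=(\eta b^{-\varepsilon})^\nu$. For $w\geq0$, let $R_i$ be the total weight
of the other points in the bucket of $i$, so that
$\E R_i\leq\pi\norm{w}_1$. As in the proof of (\ref{eq:hayashi}), the
subadditivity and concavity of $t\mapsto t^r$ give
\[
\E\sum_iw_i(w_i+R_i)^r\leq\norm{w}_p^p+\pi^r\norm{w}_1^p .
\]
The left side is the left side of (\ref{eq:disp}). Hence this family is
$(1,\eta b^{-\varepsilon})$-dispersive.

Concatenate the two families. By Lemma \ref{lem:concat}, the result $(h_y)$ is
$(1+\eta,\eta b^{-r})$-dispersive. Let $A$ be its matrix (\ref{eq:matrix}). For
large $C_2$ we have $n\leq b^\varepsilon$, and so
$q'\leq\delta^{-C}b^{\varepsilon(\nu+1)}$. Thus
\[
d\leq b^{r+\varepsilon}q'\leq\delta^{-C}b^{r+\gamma},\qquad
m\leq b^{p+2\varepsilon}q'^2\leq\delta^{-C}b^{p+\gamma}.
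\]
The running time follows from Theorem \ref{thm:hash}.

\textbf{On the upper bound.} Let $x$ be $k$-sparse, and let $w=|x|$
coordinatewise. Then $\norm{w}_1^p\leq k^r\norm{x}_p^p$. Since $k\leq b$,
\begin{equation}\label{eq:excess}
\E\norm{(h_y)_*w}_p^p\leq(1+2\eta)\norm{x}_p^p .
\end{equation}
The left side is at least $\norm{Ax}_p^p$, and $2\eta\leq\delta$.

\textbf{On the lower bound.} Fix a seed and a nonempty bucket $B$. Let
$\alpha=\max_{i\in B}w_i$ and $\beta=\sum_{i\in B}w_i-\alpha$. Put
\[
P_B=\sum_{i\in B}w_i^p,\qquad\Delta_B=(\alpha+\beta)^p-P_B .
\]
We have $P_B\leq\alpha^p+\alpha^r\beta$. By convexity,
$(\alpha+\beta)^p\geq\alpha^p+p\alpha^r\beta$. Hence
$\Delta_B\geq r\alpha^r\beta$. By convexity again,
\[
\Bigl|\sum_{i\in B}x_i\Bigr|^p\geq(\alpha-\beta)_+^p\geq\alpha^p-p\alpha^r\beta
\geq P_B-(p+1)\alpha^r\beta\geq P_B-\frac3r\Delta_B .
\]
By (\ref{eq:excess}), $\E\sum_B\Delta_B\leq2\eta\norm{x}_p^p$. Summing over the
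buckets and averaging over the seeds gives
$\norm{Ax}_p^p\geq(1-6\eta/r)\norm{x}_p^p\geq(1-\delta)\norm{x}_p^p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $a_t$ be the $t$-th largest absolute value in a given row, where $t\leq k$.
Applying $A$ to the signs of the $t$ largest entries of that row gives
$(ta_t)^p\leq3t/2$. Thus $a_t^p\leq(3/2)t^{-r}$.

Write $A=A'+A''$, where $A'$ keeps the $k$ largest entries of each row. Let $x$
have independent random signs on a uniformly random set of size $k$. By
Jensen's inequality for the signs and the subadditivity of $t\mapsto t^{p/2}$,
\[
\E\norm{A'x}_p^p\leq\frac kN\sum_{j,i}|A'_{ji}|^p
\leq\frac kN\cdot\frac{3mk^{2-p}}{2(2-p)}
\leq\frac{3k}{2(2-p)}\cdot\frac m{k^p},
\]
where the last step uses $N\geq k^2$. The entries of $A''$ satisfy
$|A''_{ji}|^p\leq(3/2)k^{-r}$, and each column has $p$-th power sum at most
$3/2$. Hence $\E\norm{A''x}_2^2\leq(3/2)^{2/p}k^{1-r(2-p)/p}$, and so
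\[
\E\norm{A''x}_p^p\leq m^{1-p/2}\bigl(\E\norm{A''x}_2^2\bigr)^{p/2}
\leq\frac{3k}2\Bigl(\frac m{k^p}\Bigr)^{1-p/2}.
\]
Since $k/2\leq\E\norm{Ax}_p^p\leq2\E\norm{A'x}_p^p+2\E\norm{A''x}_p^p$, the
ratio $m/k^p$ is bounded below by a positive constant depending only on $p$.

For the second claim, each column has an entry of absolute value at least
$(2d)^{-1/p}$. If $N\geq km$, then some row contains $k$ such entries. The
bound on $a_k$ gives $1/(2d)\leq(3/2)k^{-r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recovery}]
Let $z=\hat x-x$, and let $S$ index the $k$ largest entries of $x$ in absolute
value. Split $S^c$ into blocks $T_1,T_2,\dots$ of size $\lceil9^{p'}\rceil k$,
in decreasing order of $|z_i|$; the last block may be smaller. Each entry on
$T_{j+1}$ is at most the average absolute value on $T_j$. Therefore
\[
\sum_{j\geq2}\norm{z_{T_j}}_p\leq\xi,\qquad\text{where }
\xi=\tfrac19k^{-1/p'}\norm{z_{S^c}}_1 .
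\]
By (\ref{eq:rip}), $\norm{z_{S\cup T_1}}_p\leq2\norm{Az}_p+3\xi$. It follows
that
\begin{equation}\label{eq:nsp}
\norm{z_S}_1\leq2k^{1/p'}\norm{Az}_p+\tfrac13\norm{z_{S^c}}_1,\qquad
\norm{z}_p\leq2\norm{Az}_p+4\xi .
\end{equation}
Comparing the objective in (\ref{eq:est}) at $\hat x$ and at $x$ gives
\[
\norm{z_{S^c}}_1+4k^{1/p'}\norm{Az}_p\leq\norm{z_S}_1+2\sigma_k(x)+8k^{1/p'}\norm{e}_p .
\]
We insert the first inequality in (\ref{eq:nsp}) and divide by $k^{1/p'}$. This
gives
\[
6\xi+2\norm{Az}_p\leq2k^{-1/p'}\sigma_k(x)+8\norm{e}_p .
\]
The second inequality in (\ref{eq:nsp}) completes the proof.
\end{proof}

\end{document}
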